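\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[dvipsnames,x11names,table]{xcolor}
\usepackage{fullpage}
\usepackage[font=small,labelfont=bf]{caption}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks=true,urlcolor=Blue,citecolor=DeepSkyBlue4,linkcolor=DeepPink4}
\setlist{itemsep=0pt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\Oh}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\wie}{\mathrm{Wiener}}
\newcommand{\tu}{t_{\mathrm{u}}}
\newcommand{\tq}{t_{\mathrm{q}}}
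\newcommand{\coldef}[1]{{\em\color{DeepPink4}#1}}
\newcommand{\new}[1]{\textcolor{DeepPink4}{#1}}
\newcommand{\mybox}[2]{\begin{center}\colorbox{Honeydew2}{\begin{minipage}{#1\linewidth}#2\end{minipage}}\end{center}}

\title{Establishing Two Barriers for Distances in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the hardness of computing distances in weighted planar graphs.
Under edge length updates, distance queries can be answered offline in time $\Ot(\sqrt n)$ per operation~\cite{DGW22}.
The matching lower bound~\cite{AD16} assumes the APSP conjecture, a refutation of which has recently been announced~\cite{AV26}.
We prove lower bounds of two kinds, neither of which uses that conjecture.
\begin{enumerate}
\item The square-root barrier for dynamic planar distances follows from the Strong Exponential Time Hypothesis (SETH), and also from the Hyperclique Hypothesis.
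Under either one, $n^{1/2-o(1)}$ amortized time per operation is necessary, even offline and after any polynomial preprocessing.
More generally, update time $n^{\alpha}$ with $\alpha<1/2$ forces query time $n^{1-\alpha-o(1)}$, which matches the known offline trade-off.

\item Static problems face a superlinear barrier.
Under the Hyperclique Hypothesis, the sum of all distances in a planar graph (the Wiener index) requires time $n^{4/3-o(1)}$, and the diameter of a graph embedded in the projective plane requires time $n^{6/5-o(1)}$.
To our knowledge, these are the first superlinear lower bounds for these problems on any fixed surface.
\end{enumerate}
The dynamic bound comes from a grid in which the candidate shortest paths follow arithmetic progressions.
By the Chinese Remainder Theorem, the position of a path at a suitable depth reveals any few variables of the assignment that the path encodes.
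The static bounds come from comparing two routes whose large Monge terms cancel.
\end{abstract}

\section{Introduction}

In the dynamic distance problem, the edge lengths of a graph change over time, and queries ask for the current distance between two given vertices.
The problem is \emph{online} if each query has to be answered before the next operation is revealed, and \emph{offline} if all the operations are given at the start.

For $n$-vertex planar graphs, the data structure of Fakcharoenphol and Rao~\cite{FR06}, with improvements by Klein~\cite{Klein05}, takes time $\Ot(n^{2/3})$ per operation online.
Das, Probst Gutenberg, and Wulff-Nilsen~\cite{DGW22} achieved $\Ot(\sqrt n)$ offline, and also online when lengths only decrease.
For every $\alpha\in[0,1/2]$, their offline algorithm can be tuned to update time $\Ot(n^\alpha)$ and query time $\Ot(n^{1-\alpha})$.

Two relaxations admit faster algorithms.
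In undirected planar graphs, $(1+\eps)$-approximate distances can be maintained in time $n^{o(1)}$~\cite{FGPP24}.
For reachability in planar digraphs, Karczmarz and W{\l}odarczyk~\cite{KW26} recently gave an offline algorithm with time $\Oh(n^{0.49})$ per operation.
They ask which dynamic planar problems cannot be solved in time below $\sqrt n$.
This paper answers their question for exact distances, assuming SETH.

\subsection{The square-root barrier after APSP}

Until recently, the case of exact distances seemed closed.
Abboud and Dahlgaard~\cite{AD16} stored a $k\times k$ matrix in a planar graph with $\Theta(k^2)$ vertices, in such a way that its $(\min,+)$-product with a vector can be read off with $\Oh(k)$ operations.
Time $\Oh(n^{1/2-\eps})$ per operation would thus give a truly subcubic algorithm for the $(\min,+)$-product of matrices, and hence for All Pairs Shortest Paths (APSP).

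Such an algorithm for APSP has now been announced~\cite{AV26}.
As observed in~\cite{KW26}, this takes away the basis of the barrier.
The reduction of~\cite{AD16} remains correct, but the bound it gives now depends on the unknown exponent of the $(\min,+)$-product.
For online data structures, one can run the same reduction from the Online Matrix-Vector (OMv) conjecture~\cite{HKNS15}.
Offline this does not help, since OMv becomes Boolean matrix multiplication.
It is therefore conceivable that the new algebraic methods lead to faster algorithms for dynamic planar distances too.

\mybox{0.8}{Does the square-root barrier for dynamic planar distances survive without the APSP conjecture?}

\begin{table}[t]
\centering\footnotesize
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
\rowcolor{Honeydew2}
problem & bound & assumption & reference\\ \hline
dynamic planar distances & $\Ot(n^{2/3})$, online & none & \cite{FR06,Klein05}\\
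 & $\Ot(n^{1/2})$, offline & none & \cite{DGW22}\\
 & $\ge n^{1/2-o(1)}$, offline & APSP (see~\cite{AV26}) & \cite{AD16}\\
 & \new{$\ge n^{1/2-o(1)}$, offline} & \new{SETH or Hyperclique} & \new{Theorem~\ref{thm:dynamic}}\\ \hline
the same, unweighted & $\ge n^{1/3-o(1)}$, online & OMv & \cite{AD16}\\
 & \new{$\ge n^{1/3-o(1)}$, offline} & \new{SETH or Hyperclique} & \new{Corollary~\ref{cor:unweighted}}\\ \hline
planar Wiener index & $\Ot(n^{11/6})$ & none & \cite{Cabello19}\\
 & \new{$\ge n^{4/3-o(1)}$} & \new{Hyperclique} & \new{Theorem~\ref{thm:wiener}}\\ \hline
projective-planar diameter & \new{$\ge n^{6/5-o(1)}$} & \new{Hyperclique} & \new{Theorem~\ref{thm:diameter}}\\ \hline
\end{tabular}
\caption{Selected earlier bounds and the new ones. For dynamic problems the entry is the larger of the update time and the query time. An offline lower bound also applies online.}
\label{tab:results}
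\end{table}

\subsection{Our main theorems}

We show that it does, under either of two standard hypotheses: SETH~\cite{IP01} and the Hyperclique Hypothesis~\cite{LVW18}.
Both are stated in Section~\ref{sec:prelim}, and Table~\ref{tab:results} gives a summary of the results.
All our lower bounds apply to randomized algorithms with bounded error.

\begin{theorem}\label{thm:dynamic}
Let $\alpha,\beta\ge0$ and $\kappa\ge1$ be constants with $\alpha<1/2$ and $\alpha+\beta<1$.
Suppose that there is an algorithm which, given an $n$-vertex undirected planar graph with positive integer edge lengths of size $\Oh(n)$ and a sequence of $\tu$ length updates and $\tq$ distance queries, answers all the queries in time
\[
\Oh\big(n^\kappa+\tu\cdot n^\alpha+\tq\cdot n^\beta\big).
\]
Then SETH and the Hyperclique Hypothesis are both false.
\end{theorem}

The case $\alpha=\beta$ is the square-root barrier.
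Together with~\cite{DGW22}, the theorem determines the offline complexity of the problem up to subpolynomial factors: $n^{1/2}$ per operation, and query time $n^{1-\alpha}$ for every update exponent $\alpha<1/2$.
Together with~\cite{KW26}, it separates directed reachability from undirected distances under SETH.
The bound extends to a single fixed pair of vertices, to maximum flow, and to monotone updates (Corollary~\ref{cor:variants}).
For unweighted graphs we obtain the exponent $1/3$ (Corollary~\ref{cor:unweighted}).

We next turn to static problems.
The \coldef{diameter} of a connected graph is its largest distance, and the \coldef{Wiener index} is the sum of the distances over all unordered pairs of vertices.
Cabello~\cite{Cabello19} gave the first subquadratic algorithms for both in weighted planar graphs, and the diameter can now be computed in time $\Ot(n^{5/3})$~\cite{GKMSW21}.
For unweighted graphs, subquadratic algorithms exist on every fixed surface and in every minor-free class~\cite{DHV22,LW24,KPPS25}.
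We know of no earlier result that excludes near-linear time for either problem in any of these classes.

\begin{theorem}\label{thm:wiener}
Under the Hyperclique Hypothesis, for no $\eps>0$ can the Wiener index of an $n$-vertex undirected planar graph with polynomially bounded positive integer edge lengths be computed in time $\Oh(n^{4/3-\eps})$.
\end{theorem}

\begin{theorem}\label{thm:diameter}
Under the Hyperclique Hypothesis, for no $\eps>0$ can the diameter of an $n$-vertex undirected graph embedded in the projective plane, with polynomially bounded positive integer edge lengths, be computed in time $\Oh(n^{6/5-\eps})$.
\end{theorem}

Projective-planar graphs exclude $K_7$ as a minor, so Theorem~\ref{thm:diameter} also covers weighted $K_7$-minor-free graphs.
Two questions are \emph{not} settled here.
We prove no lower bound for the diameter of planar graphs, and we do not close the gap between $n^{1/2}$ and $n^{2/3}$ for online distances.

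\subsection{Encoding constraints in planar graphs}

Reductions from SETH to distance problems in sparse graphs, such as that of Roditty and Vassilevska Williams~\cite{RV13}, let many vertices communicate with many others through a few shared coordinates.
The resulting graphs are far from planar.
Some SETH-based bounds are nevertheless known for planar graphs, for problems in which one answer aggregates many distances.
Examples are the closest pair of sets~\cite{ACK20} and the dynamic diameter~\cite{AMW23}.
In our setting an answer is a single distance, so one path has to verify an entire assignment.
Yet a path that crosses a separator remembers only the vertex at which it crosses.

\mybox{0.85}{A path need not remember the whole assignment at once. It can cross many separators, at a different vertex each time, so that each crossing reveals the few variables of one constraint. Convex edge lengths keep the crossings consistent with each other.}

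We borrow several ingredients.
Grids whose rows have increasing lengths come from~\cite{GPPR04,AD16}, and the division of the operations into phases comes from~\cite{AD16}.
Realizing a Monge matrix by a planar grid is a known technique, see~\cite{CO20}.
The Chinese Remainder Theorem has been used before to pack coordinates in fine-grained reductions, for instance by Chen~\cite{Chen18}.
The proof of Theorem~\ref{thm:diameter} uses Elekes' configuration of points and lines with many incidences~\cite{Elekes02}.

\paragraph{Organization of the paper.}
Section~\ref{sec:overview} explains the reductions informally.
Section~\ref{sec:prelim} states the hypotheses and two elementary tools.
Theorem~\ref{thm:dynamic} and its corollaries are proved in Sections~\ref{sec:shift} and~\ref{sec:dynamic}.
Section~\ref{sec:routes} builds the graph that is common to the static bounds, which are proved in Sections~\ref{sec:wiener} and~\ref{sec:diameter}.
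Open problems are collected in Section~\ref{sec:conclusion}.

\section{Overview}\label{sec:overview}

\subsection{Why one layer of updates is not enough}

The reduction of~\cite{AD16} works in phases.
Phase $i$ assigns a length $A(i,x)$ to the $x$-th of $k$ special edges.
Query $j$ then returns, up to a known offset, the minimum of $A(i,x)+B(x,j)$ over all $x$, where $B$ is stored in the graph.
The algorithm examines $k^3$ triples $(i,j,x)$ with $\Oh(k^2)$ operations, which is where the factor $k=\sqrt n$ comes from.
However, each term depends on only two of the three indices, so matrix multiplication techniques apply.
To encode satisfiability, we split the variables among $i$, $j$, and $x$.
A clause may then involve all three parts.
It involves only a few variables of each part, and this is what we exploit.

\subsection{Paths along arithmetic progressions}

We build a grid with the following property.
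For query $j$, the shortest paths are indexed by a starting column $x$, and they all have the same length.
The grid is divided into rounds, and in each round every such path moves exactly $j$ columns to the right.
After $\gamma$ rounds, the path is in column $x+\gamma j$.

A round is a sequence of layers with labels $1,2,3,\dots$, and the layer with label $i$ offers one step to the right at price $2i$.
The endpoints of query $j$ offer any number of steps at price $2j+1$.
Hence a shortest path accepts exactly the offers with $i\le j$.

We now group the variables into blocks and give each block its own prime $q$.
A block of the first kind takes the value $x\bmod q$, and a block of the second kind takes the value $(x+j)\bmod q$.
Consider a constraint on a few blocks.
Choose $\gamma$ congruent to $0$ modulo its primes of the first kind, and to $1$ modulo its primes of the second kind.
Then the column $x+\gamma j$ determines the values of all these blocks.
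So the constraint can be checked by penalties on a single layer placed after round $\gamma$.
These penalties may depend on the phase, which holds the remaining variables.
Since a constraint involves few primes, $\gamma$ is small, and the graph is larger than that of~\cite{AD16} only by a factor $n^{\delta}$, for an arbitrarily small $\delta>0$.

\subsection{Two routes}

For the static bounds we look for a tetrahedron $(u,v,z,h)$ in a $3$-uniform hypergraph.
There are four triples to verify.
A source vertex verifies $(u,v,h)$, and a target vertex verifies $(u,v,z)$.
Each source is connected to each target by two routes.
The left route passes through a grid that stores the triples $(u,z,h)$, and the right route through a grid that stores the triples $(v,z,h)$.

A planar grid can store an arbitrary table only as a small perturbation of a large Monge term.
We give both routes essentially the same Monge term, so it cancels in the \emph{difference} of their lengths.
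The two routes then have equal length exactly for the tetrahedra.
Such ties are counted by a second difference of the Wiener index, as one route is lengthened and the other shortened.

\subsection{A half twist}

The diameter sees the smaller of the two lengths, so we need the Monge terms to cancel in their \emph{sum}.
They must therefore have opposite signs.
The two routes form a closed band, and opposite signs correspond to a M\"obius band.
This is why the projective plane appears.
A source must also know the value of the Monge term in advance, in order to balance the two routes.
We choose a strictly Monge matrix with few distinct values in each row, and create a copy of the source for each value.
These copies reduce the exponent from $4/3$ to $6/5$.

\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{0,1,\dots,k-1\}$.
The model of computation is the word RAM with logarithmic word size.
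Randomized algorithms may err with probability $1/3$ on each answer.
Our reductions are non-adaptive and ask for polynomially many answers.
So, at the cost of a logarithmic factor, we may repeat the algorithm, take majorities, and assume that all the answers are correct.

\subsection{Hardness assumptions}

\begin{definition}
Let $p>c\ge3$ be constants.
An instance of \coldef{$(c,p)$-Hyperclique} consists of $p$ parts, each a copy of $[N]$, and a set of hyperedges, each made of $c$ vertices from distinct parts.
The task is to decide whether one can choose a vertex from each part so that every $c$ of the chosen vertices form a hyperedge.
For $(c,p)=(3,4)$, a solution is called a \coldef{tetrahedron}.
\end{definition}

\begin{hypothesis}[Hyperclique Hypothesis~\cite{LVW18}]
For all $p>c\ge3$ and $\eps>0$, no algorithm solves $(c,p)$-Hyperclique in time $\Oh(N^{p-\eps})$.
\end{hypothesis}

\begin{hypothesis}[SETH~\cite{IP01}]
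For every $\eps>0$ there is $c$ such that no algorithm solves $c$-SAT on $\nu$ variables in time $\Oh(2^{(1-\eps)\nu})$.
\end{hypothesis}

The static bounds use only the case $(c,p)=(3,4)$ of the Hyperclique Hypothesis.
For the dynamic bound, the following standard observation lets us treat both hypotheses together.

\begin{lemma}\label{lem:seth}
Suppose that there is $\eps>0$ such that, for every $c\ge3$ and all sufficiently large $p$, the problem $(c,p)$-Hyperclique can be solved in time $\Oh(N^{(1-\eps)p})$.
Then SETH and the Hyperclique Hypothesis are both false.
\end{lemma}
\begin{proof}
For the Hyperclique Hypothesis this is immediate.
For SETH, assume $\eps\le1/2$ and take a $c$-CNF formula on $\nu$ variables.
Choose a sufficiently large $p>2c$ and split the variables into $p$ groups of size $\lceil\nu/p\rceil$, adding dummy variables if needed.
The vertices of a part are the $N=2^{\lceil\nu/p\rceil}$ assignments to one group.
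Assignments to $c$ groups form a hyperedge if they satisfy every clause whose variables all lie in these groups.
Each clause lies within some $c$ groups, so the solutions are exactly the satisfying assignments.
The instance is built in time $N^c\nu^{\Oh(1)}$ and solved in time $\Oh(2^{(1-\eps)\nu})$, where $\eps$ does not depend on $c$.
\end{proof}

\subsection{Removing directions}

The static constructions are easiest to describe as acyclic digraphs with arbitrary integer lengths.
The next lemma makes them undirected and positive.

\begin{lemma}\label{lem:undirect}
Let $G$ be an acyclic digraph on $n$ vertices whose edges $e$ have integer lengths $w(e)$ with $|w(e)|\le w_{\max}$.
Let $\psi\colon V(G)\to\{1,\dots,n\}$ be a topological numbering, and let $\Omega=nw_{\max}+1$.
Let $G^\circ$ be the undirected graph in which each edge $e=(a,b)$ gets the length $w(e)+\Omega\cdot(\psi(b)-\psi(a))$.
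These lengths are positive, and whenever $t$ is reachable from $s$ in $G$,
\[
\dist_{G^\circ}(s,t)=\dist_G(s,t)+\Omega\cdot(\psi(t)-\psi(s)).
\]
Moreover, every shortest $(s,t)$-path in $G^\circ$ is then a directed path of $G$.
\end{lemma}
\begin{proof}
Positivity follows from $\Omega>w_{\max}$.
Along a simple $(s,t)$-path of $G^\circ$, the values $w(e)$ sum to a number of absolute value less than $\Omega$.
The total variation of $\psi$ along the path is $\psi(t)-\psi(s)$ if the path is directed, and is larger by at least $2$ otherwise.
So every directed path is shorter than every other path, and the formula follows.
\end{proof}

\subsection{Monge grids}

An integer matrix $M$ indexed by $[H]\times[Y]$ is \coldef{supermodular} if
\[
M(h+1,y+1)-M(h+1,y)\ \ge\ M(h,y+1)-M(h,y)
\]
for all $h\in[H-1]$ and $y\in[Y-1]$.
It is \coldef{submodular} if $-M$ is supermodular.
Reversing the order of the rows exchanges the two properties.

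The \coldef{Monge grid} of $M$ is the acyclic digraph on $[H]\times[Y]$ with edges $(h,y)\to(h,y+1)$ of length $M(h,y+1)-M(h,y)$ and edges $(h,y)\to(h+1,y)$ of length $0$.
We call $(h,0)$ its $h$-th \coldef{input} and $(H-1,y)$ its $y$-th \coldef{output}.
In the usual drawing, the outer face visits the inputs in increasing order and then the outputs in increasing order.

\begin{lemma}\label{lem:monge}
If $M$ is supermodular, then the distance from the $h$-th input to the $y$-th output of its Monge grid is $M(h,y)-M(h,0)$.
\end{lemma}
\begin{proof}
For each $y'<y$, a path steps from column $y'$ to column $y'+1$ once, in some row $h'\ge h$.
By supermodularity this step is cheapest in row $h$.
The path that takes all these steps in row $h$ has the stated length.
\end{proof}

\section{The shift grid}\label{sec:shift}

In this section we construct a planar graph whose shortest paths sample its layers along arithmetic progressions.
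The parameters are integers $J\ge2$, $\Gamma\ge1$, and $W\ge\Gamma J$, and a list $\gamma_1,\dots,\gamma_m\in\{0,\dots,\Gamma\}$.
We are also given \coldef{penalty functions} $\pi_1,\dots,\pi_m\colon\{0,\dots,W\}\to\{0,1\}$.
Put $L=W+J+1$.

The \coldef{shift grid} is undirected.
Its vertices are arranged in horizontal \coldef{levels}, and each level has one vertex in each of the columns $0,\dots,W$.
The edges between two consecutive levels form a \coldef{layer}.
There are three types of layers.
\begin{itemize}
\item A \coldef{plain layer} has a vertical edge of length $L$ in each column.
\item A \coldef{shift layer with label $i$} has the same vertical edges.
In addition, for each $y<W$, a diagonal edge of length $L+2i$ joins column $y$ of the upper level to column $y+1$ of the lower level.
\item The $k$-th \coldef{test layer} has a vertical edge of length $L+\pi_k(y)$ in each column $y$.
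\end{itemize}
From top to bottom, the graph has three parts.
\begin{enumerate}
\item There are $J$ \coldef{entry levels} with indices $0,1,\dots,J-1$, joined by plain layers.
\item Below the last entry level come $\Gamma$ \coldef{rounds}.
Each round consists of $J-1$ shift layers with labels $1,\dots,J-1$.
For each $k$, the $k$-th test layer is inserted after exactly $\gamma_k$ rounds.
\item The level at the bottom of the second part is the first of $J$ \coldef{exit levels}.
These have indices $J-1,\dots,1,0$ and are joined by plain layers.
\end{enumerate}
In an entry or exit level with index $r$, consecutive vertices are joined by horizontal edges of length $2r+1$.
The other levels have no horizontal edges.
The shift grid is a subgraph of a grid with one diagonal in each cell, so it is planar.
It has $\Oh(W\cdot(\Gamma J+m))$ vertices, and its edge lengths are $\Oh(W)$.

For $j\in[J]$, let $s_j$ be the vertex in column $0$ of the entry level $j$, and let $t_j$ be the vertex in column $W$ of the exit level $j$.
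Let $\lambda_j$ be the number of layers between them, and define
\[
D_j=L\lambda_j+(2j+1)W-\Gamma j^2.
\]

For $0\le x\le W-\Gamma j$, the \coldef{canonical path} $P_{j,x}$ starts at $s_j$ and moves horizontally to column $x$.
It then descends to the exit level $j$, using a diagonal edge exactly in the shift layers with label at most $j$.
Finally it moves horizontally to $t_j$.
This path crosses the $k$-th test layer in column $x+\gamma_kj$.

\begin{lemma}\label{lem:shift}
For every $j\in[J]$ we have $\dist(s_j,t_j)\ge D_j$.
A path from $s_j$ to $t_j$ has length $D_j$ if and only if it is a canonical path $P_{j,x}$ with $\pi_k(x+\gamma_kj)=0$ for all $k$.
\end{lemma}
\begin{proof}
Consider a path from $s_j$ to $t_j$ that makes $d$ upward steps.
It uses $\lambda_j+2d$ non-horizontal edges.
Define the \emph{surcharge} of a horizontal edge to be its length, and the surcharge of any other edge to be its length minus $L$.
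Surcharges are non-negative, and the length of the path is $L(\lambda_j+2d)$ plus its total surcharge.

For each $y<W$, mark the first step of the path from column $y$ to column $y+1$.
There are $W$ marked steps, and each is horizontal or follows a diagonal downwards.
The \emph{excess} of a marked step is its surcharge minus $2j+1$.
Thus
\begin{equation}\label{eq:length}
\text{length}=L(\lambda_j+2d)+(2j+1)W+(\text{total excess})+(\text{surcharge of unmarked steps}).
\end{equation}

We bound the total excess from below.
An entry level with index $r<j$ lies $j-r$ layers above $s_j$, and an exit level with index $r<j$ lies $j-r$ layers below $t_j$.
So every horizontal step takes place in a level with index $r\ge j-d$, and its excess $2(r-j)$ is at least $-2d$.
The marked horizontal steps contribute at least $-2dW$ in total.

A marked diagonal with label $i$ has excess $2i-2j-1$.
This is negative for $i\le j$, positive for $i>j$, and always greater than $-2J$.
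If each shift layer had at most one marked diagonal, the diagonals would contribute at least
\[
\Gamma\sum_{i=1}^{j}(2i-2j-1)=-\Gamma j^2.
\]
Each further downward crossing of a layer requires an upward crossing of that layer, so there are at most $d$ further marked diagonals.
Hence the diagonals contribute at least $-\Gamma j^2-2dJ$.
By~\eqref{eq:length}, the length is at least
\[
D_j+2d\,(L-W-J)=D_j+2d.
\]

Suppose that the length equals $D_j$.
Then $d=0$, and all the estimates above are tight.
The unmarked steps have surcharge zero, so they are vertical and carry no penalty.
All the horizontal steps take place in the two levels with index $j$.
A shift layer is crossed diagonally exactly when its label is at most $j$.
So the path is canonical and pays no penalty.
Conversely, \eqref{eq:length} shows that such a path has length $D_j$.
\end{proof}

\section{Dynamic distances}\label{sec:dynamic}

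We now reduce Hyperclique to a sequence of operations on the shift grid.
Constants in the $\Oh$-notation may depend on $c$ and $p$.

\begin{lemma}\label{lem:reduction}
Let $p>c\ge3$ and $a\ge b\ge1$ be constants with $a+b\le p$.
An instance of $(c,p)$-Hyperclique can be reduced to a sequence of $\Oh(N^{p-b+c})$ length updates and $\Oh(N^{p-a})$ distance queries on a shift grid.
This grid has $\Oh(N^{a+b+2c})$ vertices and edge lengths $\Oh(N^{a+c})$.
Apart from reading the input, the reduction takes time linear in the size of the grid and of the sequence.
\end{lemma}
\begin{proof}
Split the indices of the parts into three sets $A$, $B$, $C$ of sizes $a$, $b$, $p-a-b$.
We may assume that $N$ is large enough for the interval $[N,2N]$ to contain $a+b$ primes.
Assign a distinct prime $q_i$ from this interval to each $i\in A\cup B$.
Define
\[
K=\prod_{i\in A}q_i,\qquad J=\prod_{i\in B}q_i,\qquad \Gamma=(2N)^c,\qquad W=K+\Gamma J.
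\]
Since $b\le a$, we have $W=\Oh(N^{a+c})$.

A pair of non-negative integers $(x,j)$ \emph{encodes} the values
\[
v_i=x\bmod q_i\quad(i\in A),\qquad\qquad v_i=(x+j)\bmod q_i\quad(i\in B).
\]

\begin{claim}\label{claim:onto}
Every choice of values $v_i\in[N]$ for $i\in A\cup B$ is encoded by some $(x,j)\in[K]\times[J]$.
\end{claim}
\begin{proof}
By the Chinese Remainder Theorem, there is $x\in[K]$ with $x\equiv v_i\pmod{q_i}$ for all $i\in A$.
By the same theorem, there is $j\in[J]$ with $j\equiv v_i-x\pmod{q_i}$ for all $i\in B$.
\end{proof}

\begin{claim}\label{claim:reveal}
For every set $I$ of $c$ indices there is $\gamma_I\in[\Gamma]$ with the following property.
If $(x,j)$ encodes the values $(v_i)$, then $(x+\gamma_Ij)\bmod q_i=v_i$ for all $i\in I\setminus C$.
\end{claim}
\begin{proof}
Choose $\gamma_I$ with $\gamma_I\equiv0\pmod{q_i}$ for $i\in I\cap A$ and $\gamma_I\equiv1\pmod{q_i}$ for $i\in I\cap B$.
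These are at most $c$ congruences modulo distinct primes, each at most $2N$.
So they have a solution in $[\Gamma]$.
\end{proof}

We take the shift grid with parameters $J$, $\Gamma$, $W$, and with one test layer for each of the $m=\binom pc$ sets $I$, placed after $\gamma_I$ rounds.
It has $\Oh(W\Gamma J)=\Oh(N^{a+b+2c})$ vertices.

\paragraph{Operations.}
There is one \emph{phase} for each choice of vertices $(v_i)_{i\in C}$.
At the start of the phase we update the edges of all the test layers.
For a set $I$ and a column $y$, consider the tuple formed by $v_i$ for $i\in I\cap C$ and by $y\bmod q_i$ for $i\in I\setminus C$.
We set $\pi_I(y)=0$ if this tuple is a hyperedge, and $\pi_I(y)=1$ otherwise.
A tuple with an entry outside $[N]$ is not a hyperedge.
Then we query $\dist(s_j,t_j)$ for every $j\in[J]$.
We accept if, in some phase, the answer for some $j$ equals $D_j$.

\paragraph{Correctness.}
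Fix a phase and a pair $(x,j)$, and let $(v_i)_{i\in A\cup B}$ be the values encoded by the pair.
By Claim~\ref{claim:reveal}, we have $\pi_I(x+\gamma_Ij)=0$ if and only if $(v_i)_{i\in I}$ is a hyperedge.
So all these penalties vanish if and only if the $p$ values $v_i$ form a solution.
If we accept, then Lemma~\ref{lem:shift} provides such a pair, and a solution exists.
Conversely, let $(v_i)$ be a solution.
Claim~\ref{claim:onto} gives a pair $(x,j)$ encoding its values in $A\cup B$, and $x<K\le W-\Gamma j$.
By Lemma~\ref{lem:shift}, the $j$-th query of the phase $(v_i)_{i\in C}$ returns $D_j$.

\paragraph{Number of operations.}
There are $N^{p-a-b}$ phases.
Each has $m(W+1)=\Oh(N^{a+c})$ updates and $J=\Oh(N^b)$ queries.
Each penalty is computed with a constant number of arithmetic operations and one look-up.
\end{proof}

It remains to choose $a$ and $b$.

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
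Choose $\rho$ with $\alpha<\rho<\min(1/2,\,1-\beta)$, and let $\eps=\min(\rho-\alpha,\,1-\rho-\beta)>0$.
Fix $c\ge3$ and a large $p$.
Put
\[
\ell=\lfloor p/(2\kappa)\rfloor,\qquad b=\lfloor\rho\ell\rfloor,\qquad a=\ell-b.
\]
For large $p$ we have $a\ge b\ge1$.
Apply Lemma~\ref{lem:reduction} and run the assumed algorithm.
The edge lengths are $\Oh(n)$, as required, and $n=\Oh(N^{\ell+2c})$.
Using $b\ge\rho\ell-1$ and $a\ge(1-\rho)\ell$, we bound the three terms of the running time:
\begin{align*}
n^\kappa&=\Oh\big(N^{p/2+2c\kappa}\big),\\
\tu\cdot n^\alpha&=\Oh\big(N^{p-b+c+\alpha(\ell+2c)}\big)=\Oh\big(N^{p-\eps\ell+2c+1}\big),\\
\tq\cdot n^\beta&=\Oh\big(N^{p-a+\beta(\ell+2c)}\big)=\Oh\big(N^{p-\eps\ell+2c}\big).
\end{align*}
These bounds also cover the time taken by the reduction.
Since $\eps\ell\ge\eps p/(2\kappa)-1$, the total is $\Oh(N^{(1-\eps/(4\kappa))p})$ for all sufficiently large $p$.
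The saving $\eps/(4\kappa)$ does not depend on $c$, so Lemma~\ref{lem:seth} applies.
\end{proof}

The same construction gives several variants.

\begin{corollary}\label{cor:variants}
With polynomially bounded lengths or capacities, Theorem~\ref{thm:dynamic} remains true in each of the following settings.
\begin{enumerate}[(a)]
\item All the queries concern one fixed pair $s,t$ of vertices on the outer face.
\item The updates change edge capacities in an undirected planar graph, and the queries ask for the value of a maximum flow between two fixed vertices.
\item The updates only increase lengths, or only decrease them.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) Add a vertex $s$ adjacent to all the $s_j$, and a vertex $t$ adjacent to all the $t_j$.
The $s_j$ lie on the left side of the grid and the $t_j$ on its right side, so the graph stays planar with $s$ and $t$ on the outer face.
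Give the new edges a length larger than $\max_jD_j+2$.
To simulate a query, set the lengths of $ss_j$ and $t_jt$ to $1$, test whether $\dist(s,t)=D_j+2$, and restore the two lengths.
This adds $4\tq$ updates, and $\tq=\Oh(N^{p-b+c})$, so the bound on $\tu$ is unchanged.

(b) In the graph from (a), draw an auxiliary edge $st$ in the outer face.
Take the planar dual, with lengths as capacities, and delete the dual of the auxiliary edge.
By planar duality, $\dist(s,t)$ equals the capacity of a minimum cut between the two endpoints of the deleted edge, and hence the value of a maximum flow between them.
Parallel edges can be subdivided.

(c) Number the phases $f=0,\dots,F-1$.
In phase $f$, add $\sigma_f$ to the length of every test edge, where $\sigma_f=2f$ for increasing updates and $\sigma_f=2(F-f)$ for decreasing updates.
As penalties lie in $\{0,1\}$, the updates become monotone.
Every path from $s_j$ to $t_j$ crosses each test layer at least once, and a canonical path crosses it exactly once.
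So it suffices to compare the answer with $D_j+m\sigma_f$.
Finally, $F\le N^p=n^{\Oh(\kappa)}$.
\end{proof}

\begin{corollary}\label{cor:unweighted}
Let $\kappa\ge1$ and $\eps>0$.
If $t$ edge insertions, edge deletions, and distance queries on an unweighted undirected $n$-vertex planar graph can be processed offline in time $\Oh(n^\kappa+t\cdot n^{1/3-\eps})$, then SETH and the Hyperclique Hypothesis are both false.
\end{corollary}
\begin{proof}
Assume $\eps<1/3$ and apply Lemma~\ref{lem:reduction} with $a=b=\lfloor p/(6\kappa)\rfloor$.
Replace each edge by a path of the same length.
For a test edge use a path of length $L+1$, together with a chord that skips one of its inner vertices and is present exactly when the penalty is zero.
The resulting graph is planar and has $n=\Oh(N^{3a+3c})$ vertices, and there are $t=\Oh(N^{p-a+c})$ operations.
The running time is $\Oh(N^{p/2+3c\kappa}+N^{p-3\eps a+2c})$.
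For all sufficiently large $p$ this is $\Oh(N^{(1-\eps/(4\kappa))p})$, and Lemma~\ref{lem:seth} applies.
\end{proof}

\section{The two-route graph}\label{sec:routes}

Both static lower bounds use the graph constructed in this section.
Its data are as follows.
\begin{itemize}
\item Integers $H,Z,Q\ge2$.
\item Two integer matrices $M_1,M_2$ indexed by $[H]\times[ZQ]$.
The matrix $M_1$ is supermodular, and $M_2$ is supermodular or submodular.
\item A positive integer $\Lambda$ that bounds the absolute values of their entries.
\item A non-empty set $S$ of \coldef{sources}.
Each $s\in S$ has a \coldef{track} $h(s)\in[H]$ and two integer \coldef{offsets} $\theta_1(s),\theta_2(s)$.
\end{itemize}
For $u,v\in[Q]$ we write
\[
\tau(u,v)=\Lambda\cdot(v-Qu).
\]
The values of $\tau$ on distinct pairs differ by at least $\Lambda$.

\begin{lemma}\label{lem:routes}
From these data one can build, in time $\Oh(|S|+HZQ+ZQ^2)$, an acyclic digraph $G$ whose vertex set contains $S$ and the set $[Z]\times[Q]\times[Q]$ of \coldef{targets}, with the following properties.
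\begin{enumerate}[(1)]
\item For every source $s$ and target $t=(z,u,v)$, we have $\dist_G(s,t)=\min(R_1,R_2)$, where
\begin{align*}
R_1&=\theta_1(s)+M_1(h(s),\,zQ+u)+\tau(u,v),\\
R_2&=\theta_2(s)+M_2(h(s),\,zQ+v)-\tau(u,v).
\end{align*}
\item If $M_2$ is supermodular, then $G$ is planar.
If $M_2$ is submodular, then $G$ embeds in the projective plane.
\item The vertices can be partitioned into two sets $X_S$ and $X_T$, containing all the sources and all the targets, respectively.
Both sets induce weakly connected subgraphs, and no edge goes from $X_T$ to $X_S$.
\end{enumerate}
The edge lengths are polynomially bounded in $Q$, $\Lambda$, and the absolute values of the offsets.
\end{lemma}
\begin{proof}
The \emph{left grid} is the Monge grid of $M_1$.
The \emph{right grid} is the Monge grid of $M_2$, where we first reverse the order of the rows if $M_2$ is not supermodular.
A source $s$ with track $h$ has an edge of length $\theta_1(s)+M_1(h,0)$ to the input of the left grid that corresponds to row $h$.
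It has an edge of length $\theta_2(s)+M_2(h,0)$ to the corresponding input of the right grid.
By Lemma~\ref{lem:monge}, its distances to the $y$-th outputs of the two grids are $\theta_1(s)+M_1(h,y)$ and $\theta_2(s)+M_2(h,y)$.

For each $z\in[Z]$, the targets $(z,\cdot,\cdot)$ form a \emph{block}.
A block is a $Q\times Q$ grid with edges $(z,u,v)\to(z,u,v+1)$ of length $\Lambda$ and edges $(z,u,v)\to(z,u+1,v)$ of length $\Lambda Q$.
The output $zQ+u$ of the left grid has an edge of length $\tau(u,0)$ to $(z,u,0)$.
The output $zQ+v$ of the right grid has an edge of length $-\tau(0,v)$ to $(z,0,v)$.
This completes the digraph, which is acyclic and has the stated size.

\paragraph{Distances.}
A path from $s$ to $(z,u,v)$ passes through one of the two Monge grids and then enters block $z$, which it cannot leave.
All the paths between two given vertices of a block have the same length.
Write $h=h(s)$.
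A shortest path among those that enter from the left grid at $(z,u',0)$, where $u'\le u$, has length
\[
\theta_1(s)+M_1(h,zQ+u')+\tau(u,v)+2\Lambda Q\,(u-u').
\]
A shortest path among those that enter from the right grid at $(z,0,v')$, where $v'\le v$, has length
\[
\theta_2(s)+M_2(h,zQ+v')-\tau(u,v)+2\Lambda\,(v-v').
\]
Two entries of a matrix differ by at most $2\Lambda$.
So these expressions are minimized at $u'=u$ and $v'=v$, which proves (1).

\paragraph{Embedding.}
Along a vertical line, from top to bottom, draw the sources in the order of their tracks, and then the blocks in the order of $z$.
Draw each block as a diamond with $(z,0,0)$ on top, the vertices $(z,u,0)$ along its upper left side, and the vertices $(z,0,v)$ along its upper right side.
Let the edges to the two Monge grids leave horizontally, to the left and to the right.

Read from top to bottom, the edges on the left meet the inputs of the left grid in non-decreasing order, and then its outputs in increasing order.
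This is their order on the outer face of that grid, so the grid can be drawn in the left half-plane without crossings.
If the rows of $M_2$ were not reversed, the right side is a mirror image, and $G$ is planar.
Otherwise, the edges from the sources must reach the right grid in the opposite order.
We pass all of them through one crosscap, which reverses their order and gives an embedding in the projective plane.
This proves (2).

\paragraph{The partition.}
Let $X_S$ consist of the sources and the inputs of both Monge grids, and let $X_T$ contain the remaining vertices.
The inputs of each grid form a path, and every source is adjacent to both paths, so $X_S$ is weakly connected.
Each Monge grid remains weakly connected after its inputs are removed.
Block $z$ is adjacent to the output $zQ+1$ of both grids, so $X_T$ is weakly connected too.
Edges that end at an input start at a source or at another input, which proves (3).
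\end{proof}

In the next two sections we are given an instance of $(3,4)$-Hyperclique.
We use the letters $u,v,z,h$ for vertices of its four parts.
Let $\chi_1(u,z,h)$ be $0$ if $(u,z,h)$ is a hyperedge, and $1$ otherwise.
Define $\chi_2(v,z,h)$ likewise.
Let $T$ be the set of targets $(z,u,v)$ such that $(u,v,z)$ is a hyperedge.
If $T$ is empty, or if there is no hyperedge $(u,v,h)$, then there is no tetrahedron.
We exclude these cases.

\section{The Wiener index of planar graphs}\label{sec:wiener}

We prove Theorem~\ref{thm:wiener} by counting tetrahedra with twelve computations of the Wiener index.
First we isolate the distances between sources and targets.

\begin{lemma}\label{lem:isolate}
Let $S$ and $T$ be disjoint sets of vertices in a connected undirected planar graph $G^\circ$.
The sum of $\dist_{G^\circ}(s,t)$ over $S\times T$ can be computed from the Wiener indices of four planar graphs, each with at most twice as many vertices as $G^\circ$.
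\end{lemma}
\begin{proof}
For a vertex set $U$, let $G_U$ be obtained from $G^\circ$ by attaching a pendant edge of length $1$ to each vertex of $U$.
Pendant edges do not change the distances between other vertices.
Therefore
\[
\wie(G_{S\cup T})-\wie(G_S)-\wie(G_T)+\wie(G^\circ)=\sum_{s\in S,\,t\in T}\big(\dist_{G^\circ}(s,t)+2\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wiener}]
Let the four parts have size $N\ge2$.
Put $H=Z=Q=N$ and $\Lambda=10N^3$, and define
\begin{align*}
M_1(h,\,zQ+u)&=4h\,(zQ+u)+2\chi_1(u,z,h),\\
M_2(h,\,zQ+v)&=4h\,(zQ+v)-2\chi_2(v,z,h).
\end{align*}
In the inequality that defines supermodularity, the first term of each matrix provides a slack of $4$, and the second term takes away at most $4$.
So both matrices are supermodular.
Their entries are at most $\Lambda$ in absolute value.

Let $\lambda\in\{-1,0,1\}$.
For each hyperedge $(u,v,h)$ we create a source with track $h$ and offsets
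\[
\theta_1=-\tau(u,v)-4hu+\lambda,\qquad\theta_2=\tau(u,v)-4hv-\lambda.
\]
Lemma~\ref{lem:routes} gives a planar acyclic digraph $G_\lambda$ with $\Theta(N^3)$ vertices.

Consider a source $s=(u,v,h)$ and a target $t=(z,u',v')\in T$.
The sum $R_1+R_2$ does not depend on $\lambda$, and $(R_1-R_2)/2=D(s,t)+\lambda$, where
\[
D(s,t)=\tau(u',v')-\tau(u,v)+2h\,(u'-u-v'+v)+\chi_1(u',z,h)+\chi_2(v',z,h).
\]

\begin{claim}
The number of pairs $(s,t)\in S\times T$ with $D(s,t)=0$ equals the number of tetrahedra.
\end{claim}
\begin{proof}
If $(u',v')\ne(u,v)$, then $|D(s,t)|\ge\Lambda-4N^2-2>0$.
If $(u',v')=(u,v)$, then $D(s,t)=0$ exactly when $(u,z,h)$ and $(v,z,h)$ are hyperedges.
The triples $(u,v,h)$ and $(u,v,z)$ are hyperedges because $s\in S$ and $t\in T$.
\end{proof}

Let $F_\lambda$ be the sum of $\dist_{G_\lambda}(s,t)$ over $S\times T$.
We have
\[
\dist_{G_\lambda}(s,t)=\min(R_1,R_2)=\frac{R_1+R_2}{2}-|D(s,t)+\lambda|.
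\]
For an integer $D$, the expression $|D+1|+|D-1|-2|D|$ equals $2$ if $D=0$, and equals $0$ otherwise.
Hence $2F_0-F_1-F_{-1}$ is twice the number of tetrahedra.

Lemma~\ref{lem:undirect} turns $G_\lambda$ into a connected undirected planar graph with polynomially bounded positive lengths.
It changes each distance from $S$ to $T$ by a known amount.
So, by Lemma~\ref{lem:isolate}, each $F_\lambda$ can be obtained from four Wiener indices of planar graphs with $\Oh(N^3)$ vertices.
An algorithm with running time $\Oh(n^{4/3-\eps})$, where we may assume $\eps\le1/3$, would therefore detect a tetrahedron in time $\Oh(N^{4-3\eps})$.
\end{proof}

\section{Diameter in the projective plane}\label{sec:diameter}

We first show that the diameter can test the largest distance from a source to a target.

\begin{lemma}\label{lem:to-diameter}
Let $G$ be a digraph from Lemma~\ref{lem:routes}, and let $T$ be a non-empty set of its targets.
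In linear time one can compute a number $L$ and an undirected graph $G'$ with the following properties.
The graph $G'$ is obtained from the underlying graph of $G$ by adding pendant edges, and its lengths are positive and polynomially bounded in the size and the lengths of $G$.
Its diameter is at least $3L$ if and only if $\dist_G(s,t)\ge0$ for some $s\in S$ and $t\in T$.
\end{lemma}
\begin{proof}
Let $G^\circ$, $\psi$, and $\Omega$ be as in Lemma~\ref{lem:undirect}.
Let $\Sigma$ be the total length of the edges of $G^\circ$ plus $\Omega\cdot|V(G)|$, and put $L=4\Sigma$.
Add $L$ to the length of every edge between $X_S$ and $X_T$.
Attach a pendant vertex $s^*$ to each $s\in S$ by an edge of length $L+\Omega\psi(s)$.
Attach a pendant vertex $t^*$ to each $t\in T$ by an edge of length $L-\Omega\psi(t)$.
Each pendant vertex is placed on the same side of the partition as its neighbor.

Every path from $s$ to $t$ uses an edge between the two sides.
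A shortest such path in $G^\circ$ is directed in $G$, so it uses exactly one.
Hence
\[
\dist_{G'}(s^*,t^*)=3L+\dist_G(s,t).
\]
Each side is connected, so two vertices on the same side are at distance at most $2L+2\Sigma$.
Two vertices on opposite sides, at most one of which is pendant, are at distance at most $2L+\Sigma$.
Both bounds are less than $3L$.
\end{proof}

The next lemma provides a strictly supermodular matrix with few distinct values in each row.
Its columns are the points of an $H^2\times H$ integer grid, and the columns on which a row is constant lie on a line.

\begin{lemma}\label{lem:lines}
For $z\in[H^3]$, write $z=z_1H^2+z_0$ with $z_1\in[H]$ and $z_0\in[H^2]$.
For $h\in[H]$, define
\[
\omega(h,z)=z_0+hz_1,\qquad P(h,z)=(H^2+h)\cdot\omega(h,z).
\]
Then $\omega(h,z)\in[2H^2]$, and for each $h\in[H-1]$ the integer $P(h+1,z)-P(h,z)$ is strictly increasing in $z$.
\end{lemma}
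\begin{proof}
The range of $\omega$ is clear.
Expanding the products gives $P(h+1,z)-P(h,z)=z_0+(H^2+2h+1)\,z_1$.
This is strictly increasing in $z$ because $z_0<H^2$.
\end{proof}

We apply these lemmas to an instance with parts of unequal sizes.

\begin{lemma}\label{lem:unbalanced}
Consider an instance of $(3,4)$-Hyperclique in which $u,v,h$ range over $[H]$ and $z$ ranges over $[H^3]$, where $H\ge2$.
In time $\Oh(H^5)$ it can be reduced to computing the diameter of one undirected graph embedded in the projective plane.
This graph has $\Theta(H^5)$ vertices and polynomially bounded positive integer lengths.
\end{lemma}
\begin{proof}
Put $Q=H$, $Z=H^3$, and $\Lambda=20H^5$.
Define
\[
M_0(h,\,zQ+u)=2\big(Q\cdot P(h,z)+hu\big).
\]
We have $M_0(h+1,zQ+u)-M_0(h,zQ+u)=2\big(Q\cdot(P(h+1,z)-P(h,z))+u\big)$.
By Lemma~\ref{lem:lines}, this grows by at least $2$ whenever the column index $zQ+u$ grows by one.
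So $M_0$ satisfies the supermodular inequality with slack at least $2$.
Consequently, of the two matrices
\begin{align*}
M_1(h,\,zQ+u)&=\phantom{-}M_0(h,\,zQ+u)-\chi_1(u,z,h),\\
M_2(h,\,zQ+v)&=-M_0(h,\,zQ+v)-\chi_2(v,z,h),
\end{align*}
the first is supermodular and the second is submodular.
Their entries are at most $8H^5+2H^2+1\le\Lambda$ in absolute value.

Let $g_h=2Q(H^2+h)\le4H^3$.
For each hyperedge $(u,v,h)$ and each $w\in[2H^2]$, we create a source with track $h$ and offsets
\[
\theta_1=-\tau(u,v)-g_hw-2hu,\qquad\theta_2=\tau(u,v)+g_hw+2hv.
\]
There are at most $2H^5$ sources, and $HZQ=ZQ^2=H^5$.
Lemma~\ref{lem:routes} gives an acyclic digraph $G$ with $\Theta(H^5)$ vertices, embedded in the projective plane.

\begin{claim}
There is a tetrahedron if and only if $\dist_G(s,t)\ge0$ for some $s\in S$ and $t\in T$.
\end{claim}
\begin{proof}
For $s=(u,v,h,w)$ and $t=(z,u',v')$, let
\[
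\Delta=\tau(u',v')-\tau(u,v)+g_h\cdot(\omega(h,z)-w).
\]
Substituting into Lemma~\ref{lem:routes}(1) gives
\[
R_1=\Delta+2h(u'-u)-\chi_1(u',z,h),\qquad R_2=-\Delta-2h(v'-v)-\chi_2(v',z,h).
\]
If $(u',v')\ne(u,v)$, then $|\Delta|\ge\Lambda-8H^5>2H^2$, so $R_1$ or $R_2$ is negative.

If $(u',v')=(u,v)$, then $R_1=\Delta-\chi_1(u,z,h)$ and $R_2=-\Delta-\chi_2(v,z,h)$.
Both are non-negative exactly when $\chi_1(u,z,h)=\chi_2(v,z,h)=0$ and $\Delta=0$.
The last condition says that $w=\omega(h,z)$.
So a non-negative distance yields the tetrahedron $(u,v,z,h)$.
Conversely, for a tetrahedron $(u,v,z,h)$, the source $(u,v,h,\omega(h,z))$ is at distance $0$ from the target $(z,u,v)\in T$.
\end{proof}

Now Lemma~\ref{lem:to-diameter} completes the reduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diameter}]
Take an instance of $(3,4)$-Hyperclique.
After adding isolated vertices, we may assume that $N=H^3$ for an integer $H\ge2$.
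Split each of the parts of $u$, $v$, and $h$ into $H^2$ groups of size $H$.
Every choice of one group from each of these parts gives an instance as in Lemma~\ref{lem:unbalanced}.
There are $H^6$ such instances, and every tetrahedron belongs to one of them.
An algorithm for the diameter with running time $\Oh(n^{6/5-\eps})$, where we may assume $\eps\le1/5$, would solve all of them in time
\[
\Oh\big(H^6\cdot H^{6-5\eps}\big)=\Oh\big(N^{4-5\eps/3}\big).\qedhere
\]
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that the square-root barrier for dynamic planar distances follows from SETH, and that two static distance problems on fixed surfaces need superlinear time under the Hyperclique Hypothesis.
We close with the cases that the reductions do not reach.

\paragraph{Online distances.}
Theorem~\ref{thm:dynamic} is tight offline.
A higher lower bound for online length updates would need an argument that fails offline, because of the algorithm of~\cite{DGW22}.
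It remains open whether time $n^{1/2+o(1)}$ per operation can be achieved online.

\paragraph{Fast queries.}
Theorem~\ref{thm:dynamic} requires $\alpha<1/2$.
The reason is that the shift grid has width at least $J$, so a phase makes at least as many updates as queries.
The reduction of~\cite{AD16} also covers slow updates with fast queries.
We do not know whether that half of the trade-off follows from SETH, or whether subcubic APSP algorithms can beat it offline.

\paragraph{Planar diameter.}
The crosscap in Theorem~\ref{thm:diameter} is what gives the two Monge terms opposite signs.
Without it, both matrices in Lemma~\ref{lem:routes} are supermodular, and their main terms no longer cancel in $R_1+R_2$.

\begin{question}
Can the diameter of a weighted planar graph be computed in time $n^{1+o(1)}$?
\end{question}

Under the Hyperclique Hypothesis, such an algorithm could extend neither to the Wiener index nor to the projective plane.

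\paragraph{Unweighted graphs.}
Our static reductions use large edge lengths, and subdividing the edges destroys the bounds.
Superlinear lower bounds for unweighted graphs on a fixed surface remain open.

\begin{thebibliography}{GKMSW21}
\small

\bibitem[ACK20]{ACK20}
A.~Abboud, V.~Cohen-Addad, and P.~N. Klein.
New hardness results for planar graph problems in P and an algorithm for sparsest cut.
In \emph{STOC}, 2020.

\bibitem[AD16]{AD16}
A.~Abboud and S.~Dahlgaard.
Popular conjectures as a barrier for dynamic planar graph algorithms.
In \emph{FOCS}, 2016.

\bibitem[AMW23]{AMW23}
A.~Abboud, S.~Mozes, and O.~Weimann.
What else can Voronoi diagrams do for diameter in planar graphs?
In \emph{ESA}, 2023.

\bibitem[AV26]{AV26}
J.~Alman and V.~Vassilevska Williams.
Preprint announcing truly subquadratic 3SUM and truly subcubic APSP, 2026.
Cited as reported in~\cite{KW26}.

\bibitem[Cab19]{Cabello19}
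S.~Cabello.
Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs.
\emph{ACM Transactions on Algorithms}, 15(2), 2019.

\bibitem[Che18]{Chen18}
L.~Chen.
On the hardness of approximate and exact (bichromatic) maximum inner product.
In \emph{CCC}, 2018.

\bibitem[CO20]{CO20}
H.-C. Chang and T.~Ophelders.
Planar emulators for Monge matrices.
In \emph{CCCG}, 2020.

\bibitem[DGW22]{DGW22}
D.~Das, M.~Probst Gutenberg, and C.~Wulff-Nilsen.
A near-optimal offline algorithm for dynamic all-pairs shortest paths in planar digraphs.
In \emph{SODA}, 2022. See also arXiv:2606.01809.

\bibitem[DHV22]{DHV22}
G.~Ducoffe, M.~Habib, and L.~Viennot.
Diameter, eccentricities and distance oracle computations on $H$-minor free graphs and graphs of bounded (distance) Vapnik--Chervonenkis dimension.
\emph{SIAM Journal on Computing}, 51(5), 2022.

\bibitem[Ele02]{Elekes02}
G.~Elekes.
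Sums versus products in number theory, algebra and Erd\H{o}s geometry.
In \emph{Paul Erd\H{o}s and his Mathematics II}, 2002.

\bibitem[FGPP24]{FGPP24}
A.~Filtser, G.~Goranci, N.~Patel, and M.~Probst Gutenberg.
Near-optimal $(1+\epsilon)$-approximate fully-dynamic all-pairs shortest paths in planar graphs.
In \emph{FOCS}, 2024.

\bibitem[FR06]{FR06}
J.~Fakcharoenphol and S.~Rao.
Planar graphs, negative weight edges, shortest paths, and near linear time.
\emph{Journal of Computer and System Sciences}, 72(5), 2006.

\bibitem[GKMSW21]{GKMSW21}
P.~Gawrychowski, H.~Kaplan, S.~Mozes, M.~Sharir, and O.~Weimann.
Voronoi diagrams on planar graphs, and computing the diameter in deterministic $\tilde O(n^{5/3})$ time.
\emph{SIAM Journal on Computing}, 50(2), 2021.

\bibitem[GPPR04]{GPPR04}
C.~Gavoille, D.~Peleg, S.~P\'erennes, and R.~Raz.
Distance labeling in graphs.
\emph{Journal of Algorithms}, 53(1), 2004.

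\bibitem[HKNS15]{HKNS15}
M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak.
Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture.
In \emph{STOC}, 2015.

\bibitem[IP01]{IP01}
R.~Impagliazzo and R.~Paturi.
On the complexity of $k$-SAT.
\emph{Journal of Computer and System Sciences}, 62(2), 2001.

\bibitem[Kle05]{Klein05}
P.~N. Klein.
Multiple-source shortest paths in planar graphs.
In \emph{SODA}, 2005.

\bibitem[KPPS25]{KPPS25}
K.~Kluk, M.~Pilipczuk, M.~Pilipczuk, and G.~Stamoulis.
Faster diameter computation in graphs of bounded Euler genus.
In \emph{ICALP}, 2025.

\bibitem[KW26]{KW26}
A.~Karczmarz and M.~W{\l}odarczyk.
Breaking two barriers for dynamic planar reachability.
arXiv:2610.13473, 2026.

\bibitem[LVW18]{LVW18}
A.~Lincoln, V.~Vassilevska Williams, and R.~Williams.
Tight hardness for shortest cycles and paths in sparse graphs.
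In \emph{SODA}, 2018.

\bibitem[LW24]{LW24}
H.~Le and C.~Wulff-Nilsen.
VC set systems in minor-free (di)graphs and applications.
In \emph{SODA}, 2024.

\bibitem[RV13]{RV13}
L.~Roditty and V.~Vassilevska Williams.
Fast approximation algorithms for the diameter and radius of sparse graphs.
In \emph{STOC}, 2013.

\end{thebibliography}

\end{document}
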